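\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\La{\Lambda}
\def\de{\delta}
\def\ep{\varepsilon}
\def\lra{\leftrightarrow}
\def\nlra{\nleftrightarrow}
\def\cH{\mathcal H}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Continuity for self-destructive percolation\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In self-destructive percolation one starts from site percolation with parameter $p$, empties the infinite cluster, and then fills each empty site with probability $\de$. Let $\theta(p,\de)$ be the probability that the origin ends up in an infinite cluster. Van den Berg, Brouwer and V\'agv\"olgyi proved that on $\Z^2$ this function is continuous off a segment of the line $p=p_c$.

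We prove this on $\Z^d$ for every $d\ge2$ and identify the set of discontinuities. The main point is that, for each $p>p_c$, there is no infinite cluster at the critical value of $\de$. In fact the one-arm probability there decays at least like a power. Planar crossing arguments are replaced by a gluing inequality for this dependent model, which we prove by an entropy estimate.
\end{abstract}

\section{Introduction and outline of results}

\subsection{Background and motivation}

Self-destructive percolation was introduced by van den Berg and Brouwer \cite{BB} in connection with forest fires. We consider it on $\Z^d$, $d\ge2$. Let $X_v$ and $Y_v$, $v\in\Z^d$, be independent Bernoulli variables with parameters $p$ and $\de$ respectively. Let $K$ be the union of the infinite clusters of $X$. In the final configuration $Z$, the site $v$ is \emph{occupied} if $Y_v=1$, or if $X_v=1$ and $v\notin K$. We write $\P_{p,\de}$ for the law of $Z$, and
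\[
\theta(p,\de)=\P_{p,\de}(0\lra\infty),\qquad \de_c(p)=\inf\{\de:\theta(p,\de)>0\}.
\]
Let $\theta_0$ and $p_c$ be the percolation function and the critical value of ordinary site percolation. If $\theta_0(p)=0$, nothing burns and $\theta(p,\de)=\theta_0(p+(1-p)\de)$. At the other extreme, $\theta(1,\de)=\theta_0(\de)$. By a monotonicity property recalled in Section~\ref{basic}, the limit
\[
\de^*=\lim_{p\downarrow p_c}\de_c(p)\in[0,p_c]
\]
exists.

For $d=2$, van den Berg, Brouwer and V\'agv\"olgyi \cite{BBV} showed that $\theta$ is continuous off a segment of the line $p=p_c$. Their proof rests on an RSW-type theorem. Kiss, Manolescu and Sidoravicius \cite{KMS} then proved that $\de^*>0$ in the plane, and noted that the discontinuities there form exactly the set $\{p_c\}\times(0,\de^*]$. In contrast, the analogue of $\de^*$ vanishes for the bond model in high dimensions \cite{ADKS} and on many nonamenable graphs \cite{AST}. These last results say nothing about a possible jump along the critical curve $\de=\de_c(p)$, $p>p_c$.

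An extension of \cite{BBV} to $d\ge3$ must contain the statement $\theta_0(p_c)=0$, which was proved only in 2026. Kozma and Nitzan \cite{KN} had reduced it to a gluing inequality. That inequality was established in \cite{Le,OA}; see \cite{BR} for an exposition and the site case. For bond percolation, Wu and Yang \cite{WY} found a different proof, and Feng \cite{Fe} obtained power-law decay at $p_c$.

All these arguments use independence. Our model can be described as independent percolation in a random environment (Lemma~\ref{rep}). But a gluing inequality applied in a given environment involves the worst vertex or path of that environment, and bad ones are always present. In addition, the environment has an unbounded range of dependence.

\subsection{Outline of results}

\begin{thm}\label{main}
For every $d\ge2$, the set of points of $[0,1]^2$ at which $\theta$ is discontinuous is exactly $\{p_c\}\times(0,\de^*]$. This set is empty if $\de^*=0$.
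\end{thm}

We deduce this from a quantitative dichotomy. Let $\La_n=[-n,n]^d\cap\Z^d$ and $\pi(n)=\P_{p,\de}(0\lra\partial\La_n)$.

\begin{thm}\label{dich}
Let $d\ge2$, $p\in(p_c,1]$ and $\de\in[0,1]$. Either $\theta>0$ on a neighbourhood of $(p,\de)$, or there are $C,\alpha>0$ such that $\pi(n)\le Cn^{-\alpha}$ for all $n\ge1$.
\end{thm}

\begin{cor}\label{curve}
Let $p>p_c$ and $\de=\de_c(p)$. Then $\theta(p,\de)=0$, and there are $C,\alpha>0$ such that
\[
\pi(n)\le Cn^{-\alpha},\qquad \theta(p',\de')\le C\,(|p'-p|+|\de'-\de|)^{\alpha}
\]
for all $n\ge1$ and all $(p',\de')\in[0,1]^2$.
\end{cor}

For $d\ge3$ one would like to conclude that $\theta$ is continuous on the whole square. By Theorem~\ref{main} this is equivalent to $\de^*=0$, which we do not prove; see Remark~\ref{final}.

Section~\ref{basic} collects basic properties of the model. Section~\ref{partial} reduces continuity to the openness of $\{\theta>0\}$, as in \cite{BBV}. Section~\ref{glue} contains the main step, a gluing inequality: if every fixed path entering a box is likely to be connected to a target, then a cluster is unlikely to enter the box and miss the target.

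This formulation, and the random path used in the proof, are taken from Feng \cite{Fe}, who proved a sharper inequality for independent bond percolation. (A bound of our logarithmic form for that model, due to Demin, is reported there too.) Our proof is different. It is an entropy computation in the spirit of \cite{AKN}, suggested by the separation inequality of \cite{WY}. The dependence creates errors at places where three arms come close to each other. A counting argument of Burton--Keane type \cite{BuK} shows that the expected number of such places is bounded.

Section~\ref{fsc} turns gluing into a finite-size criterion. The renormalisation is that of \cite{KN}, and the choice of scales follows \cite{Fe}. Section~\ref{proofs} completes the proofs.

\section{Basic properties}\label{basic}

Distances $|x-y|$ and diameters refer to the supremum norm. We write $\La_t(v)=\{x:|x-v|\le t\}$ and $\partial\La_n(v)=\{x:|x-v|=n\}$. Positive association of the model is due to \cite{BB}. The following description, which we do not claim as new, makes it evident.

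\begin{lem}\label{rep}
Let $X'$ be a copy of $X$, independent of $X$ and $Y$. Declare $v$ occupied if $Y_v=1$, or if $X'_v=1$ and no neighbour of $v$ lies in $K$. This configuration has law $\P_{p,\de}$.
\end{lem}

\begin{proof}
Let $K_n$ be the set of sites joined to $\partial\La_n$ by an $X$-occupied path in $\La_n$. A site of $\La_{n-1}$ with a neighbour in $K_n$ either lies in $K_n$ or is $X$-vacant. Given $K_n$, the remaining sites of $\La_{n-1}$ are outside $K_n$, and their $X$-values are independent with parameter $p$. We may therefore replace these values by those of $X'$. Now let $n\to\infty$.
\end{proof}

From now on $Z$ is this version. It is an increasing function of the independent \emph{variables} $1-X_v$, $X'_v$, $Y_v$, which we say are \emph{located} at $v$. In particular Harris' inequality applies. We quote two further facts from \cite[Section 2]{BBV}. Their proofs, by a Poisson clock coupling and by the Burton--Keane argument, do not involve the dimension.

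\begin{lem}\label{mon}
\emph{(a)} If $p_1\le p_2<1$ and $p_1+(1-p_1)\de_1\ge p_2+(1-p_2)\de_2$, then $\P_{p_1,\de_1}$ dominates $\P_{p_2,\de_2}$.

\emph{(b)} If $\theta(p,\de)>0$, there is almost surely exactly one infinite cluster.
\end{lem}

By (a), $p+(1-p)\de_c(p)$ is nondecreasing on $(p_c,1)$, so $\de^*$ exists. Since $Z\ge Y$, we have $\de^*\le p_c$.

Let $R$ be a power of two. Call a site \emph{burnt} if it lies in an $X$-cluster of diameter at least $R$. Define $Z^R$ as in Lemma~\ref{rep}, with the set of burnt sites in place of $K$. Then $Z^R\uparrow Z$ as $R\to\infty$. Moreover $Z^R_v$ is an increasing function of the variables in $\La_{R+1}(v)$.

In the rest of this section $p>p_c$. Call $\La_j(v)$ \emph{regular} if the restriction of $X$ to it has exactly one cluster of diameter at least $j/100$, and this \emph{main cluster} meets every box $\La_{j/100}(x)\subset\La_j(v)$. We use the following standard consequence of the Grimmett--Marstrand theorem \cite{GM} (see \cite{PP} for site percolation):
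\begin{equation}\label{reg}
\P(\La_j(v)\text{ is not regular})\le Ce^{-cj}.
\end{equation}
For $j\ge1000$ a main cluster has diameter at least $j$. So if $\La_j(v)$ and $\La_{2j}(v)$ are both regular, their main clusters are nested. Hence a site lies in a finite $X$-cluster of diameter at least $R$ with probability at most $Ce^{-cR}$, and
\begin{equation}\label{trunc}
\P(Z^R_v\ne Z_v)\le Ce^{-cR}.
\end{equation}

Put $w=\lfloor\sqrt j\rfloor$. The \emph{shells} around $u$ at scale $j$ are the disjoint sets $\La_{r+w}(u)\setminus\La_r(u)$, where $r=2j+kw$ and $0\le k<\lfloor j/w\rfloor$. A shell is \emph{tight} if the restriction of $X$ to it has at most one cluster joining its inner and outer layers.

For large $j$, a shell is tight whenever all boxes of radius $\lfloor w/3\rfloor$ centred on its middle layer are regular. Indeed, the main clusters of neighbouring such boxes intersect, and every crossing meets one of them. So a shell fails to be tight with probability at most $e^{-cw}$, independently of the other shells.

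Call $u$ \emph{good at scale $j$} if one of these shells is tight and $\La_j(v)$ is regular for every $v\in\La_{2j}(u)$. This depends only on $X$ in $\La_{3j}(u)$. By the above, there is $c_1=c_1(p,d)>0$ with
\begin{equation}\label{good}
\P(u\text{ is not good at scale }j)\le Ce^{-c_1j}.
\end{equation}
Let $j_0\ge1000$ be a power of two, to be fixed later, and let $R\ge j_0$. Define $\varrho(u)$ as the least power of two $j\in[j_0,8R]$ such that $u$ is good at all the scales $j,2j,4j,\dots,8R$. If there is none, put $\varrho(u)=\infty$.

\begin{lem}\label{shield}
Let $\varrho(u)=j\le R$, and let $\La_{r+w}(u)\setminus\La_r(u)$ be a tight shell at scale $j$. Then changing $X$ on $\La_r(u)$ does not change the set of burnt sites outside $\La_{r+w}(u)$.
\end{lem}

\begin{proof}
The nested main clusters contain a path from $\La_r(u)$ to $\partial\La_{7R}(u)$. Its part after the last visit to $\La_r(u)$ crosses the shell and has diameter at least $R$. Consider a cluster of $X$ restricted to $\Z^d\setminus\La_r(u)$ that has a site outside $\La_{r+w}(u)$. If it does not meet $\partial\La_{r+1}(u)$, it is a full cluster whatever happens in $\La_r(u)$. Otherwise it crosses the shell. By tightness it then contains the above part of the path, so it is burnt whatever happens in $\La_r(u)$.
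\end{proof}

We shall need to evaluate $Z^R$ while looking at few variables. A \emph{query} at $v$ reads $X'_v$ and $Y_v$, and then reads $X$ on $\La_i(v)$ for $i=1,2,\dots$. It stops as soon as the values read so far, including those from earlier queries, show which neighbours of $v$ are burnt and also show that some specific site of $\La_{i/100}(v)$ is burnt. In any case it stops at $i=R+1$. A query at $v$ determines $Z^R_v$.

\begin{lem}\label{read}
Let $\varrho(u)\le R$. If a query at $v$ reads a variable located at $u$, and a neighbour of $v$ has been queried before, then $|v-u|\le\varrho(u)$.
\end{lem}

\begin{proof}
Suppose not, and let $j$ be the power of two with $j<|v-u|\le2j$. Then $\varrho(u)\le j\le R$, so $\La_k(v)$ is regular for all powers of two $k\in[j,R]$. We show that the query stops by radius $j$, which is a contradiction.

Suppose the earlier query stopped at radius $i$. Let $k$ be the largest power of two not exceeding $\max(j,i-1)$. Once radius $j$ has been read, $X$ is known on $\La_k(v)$. If $k=R$, the main cluster of $\La_k(v)$ is visibly burnt. If $k<R$, then $i\le2k\le R$, so some site within distance $k/2$ of $v$ is known to be burnt. That site is joined to $\partial\La_k(v)$, so it lies in the main cluster of $\La_k(v)$.

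In both cases the main cluster of $\La_j(v)$ is known to be burnt. It meets $\La_{j/100}(v)$. Every other cluster containing a neighbour of $v$ is small and has been seen in full.
\end{proof}

\section{Partial continuity results}\label{partial}

This section adapts \cite[Section 3]{BBV}. We use that $\theta_0$ is continuous on $[0,1]$. Above $p_c$ this follows from uniqueness \cite{BK}, and at $p_c$ it is the recent result quoted in the introduction. It also follows from the case $p=1$ of Theorem~\ref{dich}, whose proof does not use this section.

In the original description, couple two parameter pairs monotonically in $X$ and in $Y$. For an event $E$ depending on a finite set $V$ of sites, this gives
\begin{equation}\label{cyl}
|\P_{p,\de}(E)-\P_{p',\de'}(E)|\le|V|\big(|p-p'|+|\de-\de'|+|\theta_0(p)-\theta_0(p')|\big).
\end{equation}

\begin{prop}\label{cont}
The function $\theta$ is continuous at $z=(p,\de)$ if $\theta(z)=0$, or if $\theta>0$ on a neighbourhood of $z$.
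\end{prop}

\begin{proof}
By \eqref{cyl}, $\theta$ is a decreasing limit of continuous functions. It is therefore upper semicontinuous, which settles the first case.

In the second case $\de>0$. There is $z_0$ with $\theta(z_0)>0$ such that $\P_{z'}$ dominates $\P_{z_0}$ for all $z'$ near $z$. For $p<1$ this follows from Lemma~\ref{mon}(a). For $p=1$ take $z_0=(1,\de_0)$ with $\de_0$ slightly below $\de$.

Let $E_{m,n}$ be the event that, within $\La_n$, the origin is connected to $\partial\La_n$ and to every site of $\La_m$ that is connected to $\partial\La_n$. For $z'$ near $z$,
\[
\theta(z')\ge\P_{z'}(E_{m,n})-\P_{z_0}(\La_m\nlra\infty).
\]
By uniqueness, $\P_z(E_{m,n})\to\theta(z)$ as $n\to\infty$. Let $z'\to z$, then $n\to\infty$, then $m\to\infty$. This gives lower semicontinuity at $z$.
\end{proof}

\section{A gluing result}\label{glue}

For a large integer $\ell$, let $a=\lfloor\ell/(4d)\rfloor$ and let $R$ be the largest power of two not exceeding $\sqrt\ell$. In this section and the next, connections refer to $Z^R$ unless stated otherwise, but $\pi(n)$ still refers to $Z$. A \emph{face} is one of the $d2^d$ sets
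\[
F=\{x\in\Z^d:\ \sigma_ix_i=\ell,\ \ 0\le\sigma_kx_k\le\ell\text{ for all }k\},
\]
where $1\le i\le d$ and $\sigma\in\{-1,1\}^d$. Put $A=\La_a$ and $T=F+\La_{2a}$, and define
\[
\ep(\ell)=\max\P(\gamma\nlra T\text{ in }\La_{2\ell}),\qquad
g(\ell)=\sup\P(o\lra A,\ o\nlra T\text{ in }\Omega).
\]
The maximum is over faces and over deterministic lattice paths $\gamma\subset\La_{2a}$ from $\partial\La_{2a}$ to $A$. The supremum is over faces, finite sets $\Omega\supset\La_{4\ell}$, sites $o\in\Omega\setminus\La_{4\ell}$, and all ways of freezing the variables outside $\La_{4\ell}$. Both connections in $g(\ell)$ are within $\Omega$.

\begin{thm}\label{gluing}
Let $p>p_c$ and $0<\de<1$, and suppose that $\pi(n)\ge1/n$ for infinitely many $n$. There is $C=C(p,\de,d)$ such that, for all large $\ell$,
\[
g(\ell)\le\frac{C}{\log(1/\ep(\ell))}.
\]
\end{thm}

We first fix some constants. If $\pi(n)\ge1/n$, then reflection and Harris' inequality show that $0$ is connected to $2ne_1$ in $Z$ with probability at least $(n|\partial\La_n|)^{-2}$. So we can fix an even $L$, and then a power of two $M$, such that the event
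\[
E=\{0\text{ and }Le_1\text{ are joined by a $Z^M$-occupied path of length at most }M\}
\]
satisfies
\begin{equation}\label{E}
\P(E)\ge\exp(-c_1L/(200d)).
\end{equation}
This event is increasing and depends only on the variables in $\La_{2M+1}$. Next fix a multiple $b>2M+2$ of $L$ such that, with $h=\lceil\log_2((2d+2)b^d)\rceil$,
\begin{equation}\label{b}
24dM^2(2h+1)/b\le c_1/16.
\end{equation}
Finally take $j_0\ge b+2M+1$. Constants $C$ below may depend on these choices, but not on $\ell$.

Now fix $F$, $\Omega$, $o$ and the frozen variables. Treat sites outside $\Omega$ as vacant, and put
\[
\cD=\{o\lra A,\ o\nlra T\}.
\]

\subsection{A random path}

Consider a finite graph of maximal degree three with some distinguished leaves: one \emph{root} and several \emph{terminals}. Order the edges at each vertex uniformly at random, independently. The \emph{search} is the depth-first search from the root that follows these orders and stops at the first terminal it visits. Its stack at that moment is a path $\Gamma$. This is the lexicographically first self-avoiding path from the root to a terminal.

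Let $\gamma$ be any self-avoiding path from the root to a terminal. Delete its edges. The components that contain a vertex of $\gamma$ of original degree three are the \emph{side components}. A side component is \emph{blind} if it contains no terminal.

The third edge at a vertex of $\gamma$ leads to a terminal, without meeting the earlier part of $\gamma$, unless that vertex is the last vertex of $\gamma$ in a blind component. The event $\Gamma=\gamma$ says that $\gamma$ is preferred to every third edge that does lead to a terminal. Hence, as in \cite[Lemma 1]{Fe},
\begin{equation}\label{weight}
\P(\Gamma=\gamma)=2^{\beta(\gamma)-\nu(\gamma)},
\end{equation}
where $\beta(\gamma)$ counts the blind components and $\nu(\gamma)$ the vertices of degree three on $\gamma$. Given $\Gamma=\gamma$, each blind component is, with probability $1/2$, searched completely from its last vertex on $\gamma$. Otherwise it is not entered. The other side components are never entered.

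\begin{lem}\label{ports}
Let $U$ and $W$ be disjoint nonempty sets of leaves in a finite connected graph of maximal degree three. There is $x\in U$ such that the search with root $x$ and terminals $(U\cup W)\setminus\{x\}$ stops in $W$ with probability at least $1/|U|$.
\end{lem}

\begin{proof}
Let $f(U,W)$ be the sum of these probabilities over $x\in U$. The right side of \eqref{weight} is unchanged when $\gamma$ is reversed, so $f(U,W)=f(W,U)$. If a leaf is added to $W$, a search either stops where it did before or stops earlier at the new leaf. So $f$ is nondecreasing in $W$, and by symmetry also in $U$. Finally, $f=1$ when $U$ and $W$ are singletons.
\end{proof}

We apply the search to a graph $\cH$ that encodes the occupied sites. Partition $\Z^d$ into \emph{blocks} $z+[-b/2,b/2)^d$ with \emph{centres} $z\in b\Z^d$. A \emph{piece} is a cluster of the configuration restricted to a block. Replace each piece $D$ by a complete binary tree of height $h$. By a rule depending only on $D$, assign distinct leaves of this tree to the following objects:
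\begin{itemize}
\item a \emph{port} $(x,y)$ for each $x\in D$ and each neighbour $y$ of $x$ outside the block;
\item a terminal for each site of $D\cap A$;
\item the root, if $o\in D$.
\end{itemize}
Join the ports $(x,y)$ and $(y,x)$ whenever both exist. This defines $\cH$, which has maximal degree three. The edge orders are sampled in advance for the trees of all possible pieces, independently of the variables. At a port no choice arises.

The path $\Gamma$ exists exactly when $o\lra A$. We write $[\Gamma]$ for the union of the pieces it visits. This is a connected occupied set that contains $o$ and meets $A$.

\subsection{Junctions}

Let $B\subset\La_{4\ell}$ be a box that is a union of blocks. Let $\cH_B$ be the part of $\cH$ formed by the pieces outside $B$. A \emph{gate} of $B$ is a port $(x,y)$ with $x\notin B$ and $y\in B$. Gates are leaves of $\cH_B$. Let $\lambda(B)$ be the least length of a lattice path from $T$ to $B$ whose sites outside $B$ are occupied.

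Call $B$ a \emph{junction} if the following three conditions hold.
\begin{itemize}
\item[(J1)] $\lambda(B)<\infty$, and $o\nlra T$ in $\Omega\setminus B$.
\item[(J2)] The search visits a gate of $B$.
\item[(J3)] Either $B$ meets $A$, or, when a gate is first visited, $\cH_B$ contains a path of unvisited vertices from a gate to a terminal whose pieces are not connected to $T$ in $\Omega\setminus B$.
\end{itemize}
This event depends only on $Z^R$ outside $B$ and on the orders used before the first visit to a gate.

\begin{lem}\label{cases}
Suppose that $\cD$ occurs and $\lambda(B)<\infty$.

\emph{(a)} If $\Gamma$ contains a gate, then $B$ is a junction.

\emph{(b)} If $\Gamma$ contains no gate and at least two blind components contain one, then, given the variables and $\Gamma$, $B$ is a junction with probability at least $1/2$.

\emph{(c)} In the remaining case, given the variables and $\Gamma$, no gate is visited with probability at least $1/2$.
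\end{lem}

\begin{proof}
Condition (J1) holds, and on $\cD$ no piece connected to $o$ is connected to $T$. In (a), if $B$ does not meet $A$, the part of $\Gamma$ after its last exit from $B$ gives (J3).

In (b), among the blind components containing gates, take the one whose last vertex on $\Gamma$ comes first. With probability $1/2$ it is searched, and the first visit to a gate then happens during that search. At that time a second such component is unvisited off $\Gamma$, and so is $\Gamma$ from the last vertex of that component onwards. Together they give (J3).

In (c), it suffices that at most one specified blind component is not entered.
\end{proof}

Let $u\in\La_{3\ell}$ satisfy $\varrho(u)=j\le R$, and let $r$ be the inner radius of its first tight shell at scale $j$. Let $B_u$ be the union of the blocks that meet $\La_{r+w+1}(u)$. By Lemma~\ref{shield}, changing the variables located at $u$ does not change $Z^R$ outside $B_u$.

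\begin{lem}\label{count}
$\displaystyle\sum_{u\in\La_{3\ell}}\P(\varrho(u)\le R,\ B_u\text{ is a junction})\le C.$
\end{lem}

\begin{proof}
Fix $u$, $j$ and $r$, and let $B$ be the corresponding deterministic box. Call $X$ on $\La_r(u)$, together with $X'$ and $Y$ on $B$, the \emph{inner} variables. Let $\mathcal J$ be the event that $Z^R$ outside $B$ is the same for all values of the inner variables, and that $B$ is a junction. This event is independent of the inner variables.

If $\varrho(u)=j>j_0$, then $u$ is not good at scale $j/2$, and this is an event of the inner variables. By Lemma~\ref{shield} and \eqref{good},
\begin{equation}\label{rare}
\P(\varrho(u)=j,\ r\text{ is the chosen radius},\ B\text{ is a junction})\le Ce^{-c_1j/2}\,\P(\mathcal J).
\end{equation}
After enlarging $C$, this also holds for $j=j_0$.

Let $\mathcal M$ be the event that $\Gamma$ exists, that every occupied path from $T$ to $[\Gamma]$ meets $B$, and that some such path has length at most $\lambda(B)+|B|<\infty$. We claim that
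\begin{equation}\label{surgery}
\P(\mathcal M)\ge e^{-c_1j/8-C\sqrt j}\,\P(\mathcal J).
\end{equation}
Condition on all variables other than the inner ones and on the orders used before the first visit to a gate. Suppose that $\mathcal J$ occurs. We choose three sites of $B$.

Let $(y_1,x_1)$ be the first gate visited. Let $x_3\in B$ be the endpoint of a path attaining $\lambda(B)$. If $B$ meets $A$, take $x_2\in A\cap B$. Otherwise let $\mathcal U$ be the component of the unvisited part of $\cH_B$ that contains the path in (J3). By Lemma~\ref{ports}, $\mathcal U$ has a gate $(y_2,x_2)$ from which the search in $\mathcal U$ reaches a terminal before any other gate with probability at least $1/(2d|B|)$.

The block centres in $\La_{r-2M-1}(u)$ form a nonempty rectangular grid. Join each $x_i$ to this grid by a shortest lattice path, of length at most $C\sqrt j$, and require $Y=1$ on these paths. Join the first endpoint to the other two by shortest paths in the grid, each of at most $6dj/b$ steps. Along each step require $b/L$ consecutive copies of the event $E$. These are increasing events of the inner variables. By \eqref{E} and Harris' inequality, they all occur with probability at least $e^{-c_1j/16-C\sqrt j}$. In that case $x_1,x_2,x_3$ are connected within $B$.

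Along one grid step, only the copies of $E$ that start within distance $M$ of the common face of the two blocks can change block. So the resulting occupied walk changes block at most $4M^2$ times per step. Each passage through a piece takes at most $2h+1$ edges of $\cH$. By \eqref{b}, $\cH$ therefore contains a self-avoiding path of length at most $c_1j/16+C\sqrt j$ that runs through pieces in $B$ from $(y_1,x_1)$ to $(y_2,x_2)$, or to the terminal of $x_2$ in the first case. The search follows this path with probability at least $2^{-c_1j/16-C\sqrt j}$. If it arrives at $(y_2,x_2)$, then with probability at least $1/(2d|B|)$ it goes on to a terminal within $\mathcal U$.

When all this happens, (J1) and (J3) show that no piece of $\Gamma$ outside $B$ is connected to $T$ in $\Omega\setminus B$. Also, $x_3$ is connected within $B$ to $x_1\in[\Gamma]$. Thus $\mathcal M$ occurs, which proves \eqref{surgery}.

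Finally, given the configuration and $\Gamma$, fix a shortest occupied path from $T$ to $[\Gamma]$. If $\mathcal M$ occurs, this path has length at most $\lambda(B)+|B|$, and it meets $B$ at step $\lambda(B)$ or later. So $B$ contains one of its last $|B|+1$ sites. For given $j$ and $r$, this happens for at most $Cj^{2d}$ sites $u$. By \eqref{rare} and \eqref{surgery}, the sum in the lemma is at most
\[
C\sum_j j^{2d+1}e^{-c_1j/2+c_1j/8+C\sqrt j}<\infty.\qedhere
\]
\end{proof}

\subsection{The entropy estimate}

\begin{proof}[Proof of Theorem~\ref{gluing}]
Assume $\P(\cD)>0$, and put $\Q=\P(\,\cdot\mid\cD)$. Denote by $\omega_e$ the variables that are not frozen, and by $p_e\in(0,1)$ their parameters. If $p=1$, we count $X$ and $X'$ as frozen. We use two algorithms. Each makes queries as in Section~\ref{basic}, using only what it has read itself.

The first algorithm carries out the search. It queries $o$ and then the rest of its block. Whenever it visits a port $(x,y)$, it queries $y$ and the rest of the block of $y$, if it has not yet done so. Each query after the first is made next to an earlier one, and the first query reads nothing in $\La_{3\ell}$. So Lemma~\ref{read} gives, for $u\in\La_{3\ell}$ with $\varrho(u)\le R$:
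\begin{equation}\label{unread}
\text{if no gate of $B_u$ is visited, the search reads no variable at $u$.}
\end{equation}
Let $\cG$ be generated by all the edge orders and by the variables that the search reads. Then $\Gamma$ is $\cG$-measurable.

The second algorithm, the \emph{exploration}, finds the sites connected to $T$ within $\La_{2\ell}$. Its first query is at a site $v$ with $\La_{R+1}(v)\subset T$. It then queries the rest of $T$, and all neighbours in $\La_{2\ell}$ of sites found to be connected to $T$. Each new query is again made next to an earlier one. Let $e_1,\dots,e_\tau$ be the non-frozen variables it reads, in order, and let $\cF_t$ record the first $t$ of them. They are all located in $\La_{3\ell}$. If one is located at $u$ and $\varrho(u)\le R$, then by Lemma~\ref{read} some queried site lies in $B_u$. Hence $\lambda(B_u)<\infty$.

For Bernoulli laws with parameters $x$ and $y$, the relative entropy of the first with respect to the second lies between $2(x-y)^2$ and $(x-y)^2/(y(1-y))$. We use both bounds.

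\medskip\noindent
\emph{Step 1: the exploration must be biased.}
Under $\Q(\,\cdot\mid\Gamma=\gamma)$, the exploration finds no site of $[\gamma]$ connected to $T$. The set $[\gamma]$ contains a path as in the definition of $\ep(\ell)$, so under $\P$ this outcome has probability at most $\ep(\ell)$. The law of the exploration therefore has relative entropy at least $\log(1/\ep(\ell))$ with respect to its law under $\P$.

On $\cD$, call $e$ \emph{neutral} if flipping $\omega_e$ preserves both $\cD$ and $\Gamma$. Given $\cF_{t-1}$, $\Gamma$ and the neutrality of $e_t$, the variable $\omega_{e_t}$ has parameter $p_{e_t}$ under $\Q$. The chain rule for entropy now gives
\begin{equation}\label{lower}
\log\frac1{\ep(\ell)}\le C\,\E_\Q\sum_{t\le\tau}\Q(e_t\text{ is not neutral}\mid\cF_{t-1},\Gamma)^2.
\end{equation}

On $\cD$, call $e$ a \emph{contact} if flipping $\omega_e$ connects $o$ to $T$. A contact located at $u$ is \emph{simple} if $\varrho(u)\le R$ and $B_u$ is in case (c) of Lemma~\ref{cases}. A variable read by the exploration is \emph{exceptional} if it is neither neutral nor a simple contact.

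\medskip\noindent
\emph{Step 2: exceptional variables are few.}
Let $e$ be exceptional and located at $u$, with $\varrho(u)\le R$. If $e$ is a contact, then case (a) or (b) of Lemma~\ref{cases} applies to $B_u$.

If $e$ is not a contact, then flipping it preserves $o\nlra T$ and leaves $\cH_{B_u}$ unchanged, but changes or destroys $\Gamma$. In at least one of the two configurations, $\Gamma$ exists and contains a gate of $B_u$. Otherwise it would, in both, be the lexicographically first path from the root to a terminal in $\cH_{B_u}$. Lemma~\ref{cases}(a), applied to that configuration, shows that $B_u$ is a junction. This property is common to the two configurations.

By \eqref{good}, $\sum_{u\in\La_{3\ell}}\P(\varrho(u)>R)\le C\ell^de^{-c_1R}\le C$. Together with Lemma~\ref{count} this gives
\begin{equation}\label{exc}
\E_\Q\sum_{t\le\tau}\Q(e_t\text{ is exceptional}\mid\cF_{t-1},\Gamma)
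=\E_\Q\,\#\{\text{exceptional variables}\}\le\frac C{\P(\cD)}.
\end{equation}

\medskip\noindent
\emph{Step 3: simple contacts cost entropy.}
Put
\[
\rho_t=\Q(e_t\text{ is a contact and is not read by the search}\mid\cF_{t-1},\cG).
\]
Whether $e_t$ is a simple contact is determined by the variables and $\Gamma$. So Lemma~\ref{cases}(c) and \eqref{unread} give
\begin{equation}\label{half}
\Q(e_t\text{ is a simple contact}\mid\cF_{t-1},\Gamma)\le2\,\E_\Q[\rho_t\mid\cF_{t-1},\Gamma].
\end{equation}

Under $\P(\,\cdot\mid\cG)$, the variables not read by the search keep their original product law. The measure $\Q(\,\cdot\mid\cG)$ is this law conditioned on the decreasing event $\{o\nlra T\}$. Under that conditioning a contact has value $0$, while a variable that is not a contact keeps its parameter. Hence, if $e_t$ is not read by the search,
\[
\Q(\omega_{e_t}=1\mid\cF_{t-1},\cG)=p_{e_t}(1-\rho_t).
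\]
If it is read by the search, then $\rho_t=0$. The relative entropy of $\Q(\,\cdot\mid\cG)$ with respect to $\P(\,\cdot\mid\cG)$ equals $-\log\P(o\nlra T\mid\cG)$, and it bounds that of the exploration. By the chain rule and Jensen's inequality,
\begin{equation}\label{upper}
2\,\E_\Q\sum_{t\le\tau}p_{e_t}^2\rho_t^2
\le\log\E_\Q\Big[\frac1{\P(o\nlra T\mid\cG)}\Big]\le\log\frac1{\P(\cD)}.
\end{equation}

Insert \eqref{exc}, \eqref{half} and \eqref{upper} into \eqref{lower}, using Jensen's inequality once more. We obtain
\[
\log\frac1{\ep(\ell)}\le\frac C{\P(\cD)}+C\log\frac1{\P(\cD)}\le\frac{2C}{\P(\cD)}.\qedhere
\]
\end{proof}

\section{A finite-size criterion}\label{fsc}

Put $s=6d\ell$ and $I=\{0,e_1,2e_1,\dots,51\ell e_1\}$, where $e_1$ is again the first unit vector.

\begin{thm}\label{crit}
There is $\zeta=\zeta(d)>0$ with the following property. If $\de>0$ and, for some $\ell\ge100d$,
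\begin{equation}\label{critcond}
g(\ell)\le\zeta\qquad\text{and}\qquad\P(I\lra\partial\La_{10s})\ge1-\zeta,
\end{equation}
then $\theta(p,\de)>0$.
\end{thm}

\begin{proof}
Let $\eta>0$ be a small absolute constant. Choose $n\ge2$ with $(1-\eta)^n\le\eta$, and put $N=10ns$. Take $o=0$.

\medskip\noindent
\emph{Steering.}
Suppose that some variables have been revealed. Let $\Omega$ be finite, and let $W$ be a connected set of diameter at most $5N$. Assume that $W+\La_s$ lies in $\Omega\setminus\{o\}$ and contains no revealed variable. We claim that, with conditional probability at least $1-\eta$, the cluster $\mathcal C$ of $o$ in $\Omega$ either misses $W$ or comes within distance $3\ell$ of every site of $W$.

Apply the bound on $g(\ell)$ to all faces, and to the translates by all $x\in a\Z^d$ within distance $(3d+2)\ell$ of $W$. The number of these events is bounded in terms of $d$ and $n$. So for small $\zeta\le\eta$, with probability at least $1-\eta$, the following holds for all such $x$: if $\mathcal C$ meets $\La_a(x)$, then it meets $x+F+\La_{2a}$ for every face $F$.

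Suppose this holds, and that $\mathcal C$ comes within $4\ell$ of $z\in W$. Let $y\in\mathcal C$ minimise
\[
\Phi(y)=\sum_k(|y_k-z_k|-\ell)_+.
\]
Then $\Phi(y)\le3d\ell$, so $|y-z|\le(3d+1)\ell$. Assume that $|y_i-z_i|>3\ell$ for some $i$. Take the face normal to direction $i$ whose signs point from $y$ towards $z$. Adding any element of this face to $y$ lowers $\Phi$ by at least $\ell$. So $\mathcal C$ contains a site $y'$ with $\Phi(y')\le\Phi(y)-\ell+3da<\Phi(y)$, a contradiction. Hence $|y-z|\le3\ell$. Moving $z$ along $W$ proves the claim.

\medskip\noindent
\emph{Exploration.}
For $v\in\Z^2\times\{0\}^{d-2}$ let $Q_v=\La_N(3Nv)$. For neighbours $v,v'$, consider the axis from $3Nv$ towards $3Nv'$. Let $U_i$ be the tube of sites whose coordinate along this axis, measured from $3Nv$, lies in $[0,2N+2is]$, and whose other coordinates are within $s$ of those of the axis. Let $S_i$ be the far end of $U_i$. Thus $U_i$ enters $Q_{v'}$ to depth $2is$. To \emph{reveal} a set means to reveal all variables within distance $R+1$ of it.

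Each coarse site $v$ is untouched, ready, explored or dead. A ready site $v$ comes with a revealed set $\Omega_v$ and a target $S(v)\subset Q_v$ such that
\begin{equation}\label{inv}
\P\big(o\lra S(v)\text{ in }\Omega_v\cup Q_v\ \big|\ \text{revealed variables}\big)\ge1-\eta.
\end{equation}
To start, condition on $Y\equiv1$ on $I$, which has positive probability. The origin is then ready, with $\Omega_0=\emptyset$ and $S(0)=\partial\La_{10s}$. All other coarse sites are untouched.

To explore a ready site $v$, reveal $Q_v$. Then, for each untouched neighbour $v'$, put
\[
H_i=\{o\lra S_i\text{ in }\Omega_v\cup Q_v\cup U_i\},
\]
and reveal $U_0,U_1,\dots,U_{n-1}$ in turn. Stop at the first $i$ for which, after $U_i$ is revealed, $H_{i+1}$ has conditional probability at least $1-\eta$. Then $v'$ becomes ready, with $\Omega_{v'}=\Omega_v\cup Q_v\cup U_i$ and $S(v')=S_{i+1}$. If there is no such $i<n$, then $v'$ is dead and we call $v$ \emph{bad}.

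Nothing more is revealed near $Q_{v'}$ until $v'$ is explored, so \eqref{inv} remains valid until then. Also $H_{i+1}\subset H_i$, so when $v'$ becomes ready the cluster of $o$ really does meet $Q_{v'}$.

Consider the moment just before $v$ is explored. Let $W$ consist of $S(v)$, the incoming axis from $S(v)$ to the centre of $Q_v$, and the outgoing axis up to coordinate $2N+(2n+1)s$. For $v=0$, take only $S(0)$ and the part of the outgoing axis beyond it. Since $R+1<s$, the steering claim applies in $\Omega_v\cup Q_v\cup U_{n+1}$. With \eqref{inv}, it shows that $H_n$ has conditional probability at least $1-2\eta$.

If $H_n$ occurs and $v'$ dies, then each of $H_1,\dots,H_n$ occurred although its conditional probability at the previous stage was below $1-\eta$. This has probability at most $(1-\eta)^n\le\eta$. Hence, given the past, $v$ is bad with probability at most $12\eta$.

If only finitely many sites are explored, the origin is surrounded by a $*$-circuit of dead coarse sites. A circuit of length $k$ has at most $4k$ neighbours, and at least $k/4$ of them must be bad. The probability of this is at most
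\[
\sum_{k\ge4}k\,8^k2^{4k}(12\eta)^{k/4},
\]
which is less than $1$ for small $\eta$. So with positive probability the cluster of $o$ in $Z^R\le Z$ is infinite.
\end{proof}

The next lemma provides scales at which $\ep(\ell)$ is small.

\begin{lem}\label{paths}
Let $p>p_c$ and $\de>0$. For every $\ep>0$ there is $\alpha\in(0,1/4]$ such that $\ep(\ell)\le\ep$ for all sufficiently large $\ell$ satisfying
\begin{equation}\label{flat}
\pi(j)\le(200d\ell/j)^\alpha\,\pi(\ell)\qquad(1\le j\le\ell).
\end{equation}
\end{lem}

\begin{proof}
Taking $j=1$ gives $\pi(\ell)\ge c\ell^{-1/4}$. Let $\pi'$ be the analogue of $\pi$ for $Z^R$. By \eqref{trunc}, $|\pi'(j)-\pi(j)|=o(\pi(\ell))$ uniformly in $j\le\ell$.

Let $\kappa$ be large and let $t,\xi$ be small. Put $m=\lceil t\ell\rceil$ and $J=d2^d$. For small $\alpha$ and large $\ell$, \eqref{flat} gives $\pi'(m)\le(1+\xi/2)\pi'(\ell)$.

Let $G_x^F$ be the event that, given the variables in $\La_{m+R+1}(x)$, the conditional probability of $\{x\nlra x+F\text{ in }\La_\ell(x)\}$ is at most $\xi^{1/J}$. This event implies $x\lra\partial\La_m(x)$. If $G_x^F$ fails for every face, then by Harris' inequality the conditional probability of $x\nlra\partial\La_\ell(x)$ exceeds $\xi$. Hence, by symmetry,
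\[
J\,\P(G_x^F)\ge\pi'(m)-\frac{\pi'(m)-\pi'(\ell)}{\xi}\ge\frac{\pi'(\ell)}2.
\]

Fix $F$ and a path $\gamma$ as in the definition of $\ep(\ell)$. Let $k=\lceil\kappa/\pi(\ell)\rceil=O(\ell^{1/4})$, and choose $x_1,\dots,x_k\in\gamma$ with $|x_i|=a+i\lfloor a/k\rfloor$. Their mutual distances are much larger than $R$. In the rest of the proof, $C$ depends only on $d$.

The events $G_{x_i}^F$ and $G_{x_{i'}}^F$ are independent unless $|x_i-x_{i'}|\le3m$, which forces $|i-i'|\le Ctk$. In that case they imply that both sites are connected to distance $\lfloor|x_i-x_{i'}|/3\rfloor$. These two connections are independent, so by \eqref{flat} their joint probability is at most $C\pi(\ell)^2(k/|i-i'|)^{1/2}$ for $i\ne i'$. Summing over pairs and applying Chebyshev's inequality,
\[
\P(\text{no }G^F_{x_i}\text{ occurs})\le C(\kappa^{-1}+\sqrt t).
\]
The probability that for some $i$ the event $G^F_{x_i}$ occurs but $x_i\nlra x_i+F$ in $\La_\ell(x_i)$ is at most $k\pi'(m)\xi^{1/J}\le C\kappa\xi^{1/J}$. Since $x_i+F\subset T$ and $\La_\ell(x_i)\subset\La_{2\ell}$,
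\[
\ep(\ell)\le C(\kappa^{-1}+\sqrt t+\kappa\xi^{1/J}).
\]
Now choose $\kappa$ and $t$, then $\xi$, then $\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofs}

We first prove the dichotomy and its corollary.

\begin{proof}[Proof of Theorem~\ref{dich}]
If $\de=1$, the first alternative holds because $Z\ge Y$. If $\de=0$, only finite $X$-clusters remain, and $\pi(n)$ decays exponentially. So let $0<\de<1$, and suppose that $n^\alpha\pi(n)$ is unbounded for every $\alpha>0$. Then Theorem~\ref{gluing} applies. With its constant $C$, choose $\ep\le\zeta/4$ such that $C/\log(1/\ep)\le\zeta/2$. Take $\alpha$ from Lemma~\ref{paths}.

There are arbitrarily large $n$ with $j^\alpha\pi(j)\le n^\alpha\pi(n)$ for all $j\le n$. For such $n$, both $n$ and $\ell=\lfloor n/(100d)\rfloor$ satisfy \eqref{flat}. Lemma~\ref{paths} at scale $\ell$ and Theorem~\ref{gluing} give $g(\ell)\le\zeta/2$.

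At scale $n$, the segment $I$ contains one of the paths in the definition of $\ep(n)$, and the corresponding targets lie outside $\La_{10s}$. So $I\lra\partial\La_{10s}$ in $Z$ with probability at least $1-\zeta/4$. By \eqref{trunc}, for large $n$ the same connection holds in $Z^R$ with probability at least $1-\zeta/2$.

For this fixed $\ell$, the probabilities in \eqref{critcond} involve only the variables in a fixed finite box. Their joint law is continuous in $(p,\de)$ in total variation. Hence \eqref{critcond} holds on a neighbourhood of $(p,\de)$, and Theorem~\ref{crit} gives $\theta>0$ there.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curve}]
At $\de=\de_c(p)$ the first alternative of Theorem~\ref{dich} is impossible, so $\pi(n)\le Cn^{-\alpha}$. Put $x=|p'-p|+|\de'-\de|$. The function $\theta_0$ is differentiable on $(p_c,1]$; see \cite[Section 8.7]{Gr}, whose proof applies to sites as well. So \eqref{cyl} gives $\theta(p',\de')\le Cn^{-\alpha}+Cn^dx$ for all $n$. Take $n$ of order $x^{-1/(d+\alpha)}$ and rename the exponent.
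\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $p<p_c$ we have $\theta(p,\de)=\theta_0(p+(1-p)\de)$, which is continuous. For $p>p_c$, continuity follows from Theorem~\ref{dich} and Proposition~\ref{cont}. At $(p_c,0)$ it follows from Proposition~\ref{cont}, since $\theta$ vanishes there.

Let $p=p_c$ and $\de>\de^*$. By the definition of $\de^*$, there are $p'\in(p_c,1)$ and $\de'>\de_c(p')$ with $p'+(1-p')\de'<p_c+(1-p_c)\de$. By Lemma~\ref{mon}(a), $\theta\ge\theta(p',\de')>0$ on a neighbourhood of $(p_c,\de)$. Proposition~\ref{cont} gives continuity there.

Finally, let $0<\de\le\de^*$. Then $\theta(p_c,\de)=\theta_0(p_c+(1-p_c)\de)>0$. By Corollary~\ref{curve}, $\theta$ vanishes at the points $(p,\min\{\de,\de_c(p)\})$ with $p>p_c$. These points converge to $(p_c,\de)$ as $p\downarrow p_c$, so $\theta$ is discontinuous at $(p_c,\de)$.
\end{proof}

\begin{rem}\label{final}
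The assumption $p>p_c$ enters through \eqref{reg}. As $p\downarrow p_c$, the rate $c_1$ degenerates, and with it our bound on the number of junctions. The range at which the fire can be truncated also diverges. Some such loss is unavoidable in an argument that covers $d=2$, since $\de^*>0$ there \cite{KMS}. To decide whether $\de^*=0$ for $d\ge3$ one needs information about how a barely supercritical infinite cluster separates space, and the present method gives none.
\end{rem}

\end{document}
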